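\documentclass[10pt]{article}
\usepackage{latexsym,amssymb,amsfonts,amsmath,theorem}
\theorembodyfont{\upshape}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The Exact Order of the Error of the Ultrametric RaMOSt}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how fast the ultrametric bounds for the Viana-Bray diluted spin glass approach its free energy. For bounded symmetric couplings, at every connectivity and positive temperature in the spin glass phase, the error of the best bound with $K$ steps of replica symmetry breaking lies between two positive multiples of $K^{-4}$. The proof measures the cost of removing one level from an ultrametric Random Multi-Overlap Structure (RaMOSt), using the fact that the trial function has a fourth derivative of definite sign.
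\end{abstract}

\noindent{\em Key words and phrases:} diluted spin glasses, replica symmetry breaking, ultrametric overlap structures, rate of convergence.

\section{Introduction}

The iterative theory of M.~M\'ezard and G.~Parisi$^{\cite{mp}}$ describes a diluted spin glass through a chain of $K$ nested probability distributions. S.~Franz and M.~Leone$^{\cite{fl}}$, and D.~Panchenko and M.~Talagrand$^{\cite{pt}}$, proved that such chains give bounds on the free energy.

L.~De Sanctis$^{\cite{ds1}}$ expressed the free energy of the Viana-Bray model$^{\cite{vb}}$ as an infimum over Random Multi-Overlap Structures. In ref.~\cite{ds2} he built a factorized RaMOSt with $K$ ultrametric levels by diluting the Parisi Ansatz, and proved that it yields a bound. He observed that this bound is not always exact, and asked whether the fault lies with his cavity fields, with the weights, or with ultrametricity itself.

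The M\'ezard-Parisi formula, proved recently by OpenAI$^{\cite{oai}}$ and by D.~Panchenko$^{\cite{p26}}$, shows that ultrametric structures with unrestricted cavity fields do reach the free energy as $K\to\infty$. The formula gives no estimate for finite $K$, and does not say whether some finite $K$ is enough.

Here we answer both questions. Throughout the spin glass phase, the error of the best structure with $K$ levels is of order exactly $K^{-4}$. We assume neither weak couplings, nor large connectivity, nor closeness to the critical line. For the non-diluted SK model this exponent is familiar in the physics literature, from expansions near the critical temperature$^{\cite{parisi,jk}}$ and from numerical work at zero temperature$^{\cite{oss}}$. Full replica symmetry breaking for that model was proved by P.~Lopatto$^{\cite{lop}}$.

We begin in section \ref{cav} with the shape of the trial function along segments. There we use the positivity behind the Franz-Leone bound, together with the infinite divisibility of the Poisson law. In section \ref{rsb} we remove one level by giving its randomness, independently at each site, to one of the two neighbouring levels. An estimate of the cost of this operation leads to both the upper and the lower bound. The local computations are in the Appendices.

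\section{Model, Notations, Definitions}

Notations:\\
$\alpha,\beta>0$ are the connectivity and the inverse temperature, and $c=2\alpha$;\\
$P_z$ is a Poisson variable of mean $z$;\\
$J,J_\nu$ are independent copies of a bounded symmetric variable, not identically zero;\\
$t,t_i$ are independent copies of $\tanh(\beta J)$, and $r<1$ is the essential supremum of $|t|$;\\
$i_\nu,j_\nu$ are independent and uniform on $\{1,\dots,N\}$;\\
$C,\kappa$ are positive constants depending only on $\alpha$, $\beta$ and the law of $J$, which may change from line to line, and $A\lesssim B$ means $A\le CB$.\\
The Hamiltonian and the free energy are
\[
H_N(\sigma)=-\sum_{\nu=1}^{P_{\alpha N}}J_\nu\sigma_{i_\nu}\sigma_{j_\nu},\qquad
-\beta f=\lim_{N\to\infty}\frac1N\E\ln\sum_{\sigma\in\{\pm1\}^N}e^{-\beta H_N(\sigma)} .
\]

Let $\cX_0=[-1,1]$, and let $\cX_k$ be the compact space of probability measures on $\cX_{k-1}$. A {\em nested law} $x\in\cX_K$ generates a chain with $X_0=x$, in which $X_a$ is drawn from $X_{a-1}$. This draw is {\em level} $a$. We write $X=X_K$. Different chains are independent, and $\cF_a$ is the information up to level $a$. Conversely, a random variable on a filtered space has a nested law, obtained by taking successive conditional laws. We write $bx$ for the nested law of $bX$.

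Take parameters $0=m_0\le m_1\le\dots\le m_K\le m_{K+1}=1$. We call $m$ {\em strict} if all these inequalities are strict. Put $\Phi_\mu(Y)=\mu^{-1}\ln\E e^{\mu Y}$ and $\Phi_0=\E$. For a bounded function $Y$ of the chains define
\[
Y_K=Y,\qquad Y_{a-1}=\Phi_{m_a}(Y_a\mid\cF_{a-1}),\qquad \Phi(Y)=Y_0 .
\]
The {\em tilt} by $Y$ multiplies the transition at level $a$ by $e^{m_a(Y_a-Y_{a-1})}$. Its total density lies between $e^{-2\|Y\|_\infty}$ and $e^{2\|Y\|_\infty}$. By induction on the levels,
\begin{equation}\label{chain}
\Phi(Y+Y')=\Phi(Y)+\Phi^{Y}(Y'),
\end{equation}
where $\Phi^Y$ is computed under the tilt, and tilting by $Y$ and then by $Y'$ is tilting by $Y+Y'$.

Run the chain along the tree with leaves $\gamma\in\mathbb N^K$, branching independently at every vertex, to get values $X_\gamma$. The {\em shape} $\tau$ of $n=|\tau|\geq 1$ leaves is the matrix of the depths of their pairwise last common ancestors. Its multi-overlap is
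\[
M_\tau(x)=\E X_{\gamma^1}\cdots X_{\gamma^n},
\]
and we extend $M_\tau$ linearly to measures on $\cX_K$. Let $\xi_\gamma$ be the Ruelle cascade with parameters $m$, and let $w(\tau)$ be the probability that $|\tau|$ leaves sampled from $\xi$ have shape $\tau$. We use three standard facts$^{\cite{book}}$, valid for strict $m$:
\begin{itemize}
\item $\Phi(Y)=\E\ln\sum_\gamma\xi_\gamma e^{Y_\gamma}$;
\item every shape has $w(\tau)>0$;
\item two sampled leaves meet at depth $a$ with probability $m_{a+1}-m_a$.
\end{itemize}
For other $m$ the weights $w(\tau)$ are defined as limits.

For a finite family $\bx=(x_1,\dots,x_d)$ of nested laws with values bounded away from $\pm1$, put
\[
A_\pm=\prod_{i\le d}(1\pm X^i),\qquad S(\bx)=\Phi\Big(\ln\frac{A_++A_-}{2}\Big).
\]
Let $[\bx]$ be the nested law of $(A_+-A_-)/(A_++A_-)$ under the tilt by $\ln(A_++A_-)$.

\begin{definition}
An {\bf ultrametric structure with $K$ levels} is a pair $(\pi,m)$, where $\pi$ is a probability measure on $\cX_K$. With $x_i$ independent of law $\pi$, its trial function is
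\begin{multline*}
G(\pi,m)=\ln2+\alpha\E\ln\cosh(\beta J)+\E S(t_1x_1,\dots,t_{P_c}x_{P_c})\\
-\alpha\E\Phi\big(\ln(1+tX^1X^2)\big).
\end{multline*}
We put $G_K=\min_{\pi,m}G(\pi,m)$.
\end{definition}
The minimum exists by continuity and compactness. Since $t$ is symmetric, we always take $\pi$ invariant under $x\mapsto-x$.

In the language of ref.~\cite{ds2}, the weights are $\xi_\gamma$, the trial multi-overlaps are $M_\tau(\pi)$, and the cavity couplings are given by $\tanh(\beta\tilde J_\gamma)=tX_\gamma$. The trial function of that paper is the case in which $X_\gamma$ is a weighted sum of independent signs, one for each level.

The following operations do not change $G$. One can insert a trivial level, at which nothing is drawn. Two levels with the same parameter can be merged. A level with parameter $0$ can be absorbed into $\pi$. A last level with parameter $1$ can be removed by replacing $X$ with $\E[X\mid\cF_{K-1}]$. In particular $G_K$ is non-increasing in $K$.

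\section{Previous results}

\begin{theorem}[M\'ezard-Parisi formula]\label{mpf}
\[
-\beta f=\inf_{K\ge0}G_K .
\]
\end{theorem}
The inequality $\le$ is due to refs.~\cite{fl,pt}. Equality is the main theorem of ref.~\cite{oai}, whose hypotheses hold because $e^{\beta J\sigma\sigma'}=\cosh(\beta J)(1+t\sigma\sigma')$, $\E(-t)^n\ge0$ for all $n$, and $\E|J|<\infty$. For $J=\pm1$ it was also proved in ref.~\cite{p26}. Allowing $X=\pm1$ and non-strict $m$ does not change the infimum, by continuity.

Our aim is to estimate the error $G_K+\beta f$ from both sides.

\section{The Cavity Term of the RaMOSt}\label{cav}

In this section $K$ and $m$ are fixed. Let $\phi(x)\in\ell^2$ be the vector with coordinates $\sqrt{w(\tau)/|\tau|}\,M_\tau(x)$. Expanding the logarithm in the cascade representation gives
\[
\langle\phi(x),\phi(y)\rangle=-\Phi\big(\ln(1-XY)\big).
\]
Writing $\phi(\bx)=\phi([\bx])$, we then get from (\ref{chain})
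\begin{equation}\label{join}
S(\bx,\by)=S(\bx)+S(\by)-\langle\phi(\bx),\phi(-\by)\rangle .
\end{equation}
If the entries of $\bx$ are bounded by a fixed number less than one, then $|S(\bx)|$ and $\|\phi(\bx)\|^2$ grow at most linearly with $d$. Also $S(\bx)=0$ when $d\le1$.

We extend $S$ and $\phi$ linearly to signed measures on families, and identify a family with its Dirac mass. Juxtaposition of families defines a commutative product $*$, whose unit is the empty family $\emptyset$. Put $\|\mu\|=\|\phi(\mu)\|$, and let $\bar\mu$ be the image of $\mu$ under $\bx\mapsto-\bx$. If $\mu$ and $\nu$ have total mass zero, (\ref{join}) becomes
\begin{equation}\label{pos}
S(\mu*\nu)=-\langle\phi(\mu),\phi(\bar\nu)\rangle .
\end{equation}

Let $\chi$ be a fractional linear map from $[-1,1]$ into $(-1,1)$, with positive denominator. We denote by $\chi x$ the nested law of $\chi(X)$ under the tilt by the logarithm of the denominator. By (\ref{chain}) this action respects composition.

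\begin{lemma}\label{contr}
Let $\mu$ have mass zero.\\
(i) $\|\mu*\nu\|\le\|\nu\|_{TV}\|\mu\|$.\\
(ii) If $\mu$ is a measure on single nested laws, then $\|\chi\mu\|\le\eps(\chi)\|\mu\|$, where
\[
\eps(\chi)=\tanh\big(\tfrac12|\artanh\chi(1)-\artanh\chi(-1)|\big)<1 .
\]
\end{lemma}
{\bf Proof}. Part (i) is a standard argument for negative definite functions on semigroups$^{\cite{bcr}}$. It is enough to take $\nu=\by$. Put $b_n=\|\mu*(\by*\bar\by)^{*n}\|$. By (\ref{pos}) and the Schwarz inequality, $\|\mu*\by\|^2\le b_0b_1$ and $b_n^2\le b_0b_{2n}$. Since $b_n^2=O(n)$, iteration forces $b_1\le b_0$.

For (ii), let $\theta_b(z)=(z+b)/(1+bz)$, with $|b|<1$. Then $\theta_bx=[x,b]$, so $\theta_b$ does not increase the norm, by (i). Choose $b'$ so that $\theta_{-b'}\circ\chi$ has a symmetric image. That image is $[-\eps(\chi),\eps(\chi)]$, and so $\chi(z)=\theta_{b'}(\pm\eps(\chi)\theta_b(z))$ for some $b$. Finally, multiplication by $\eps$ multiplies $M_\tau$ by $\eps^{|\tau|}$. $\Box$

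\medskip
For a symmetric signed measure $\delta$ on $\cX_K$, let $\hat\delta$ be its image under $x\mapsto tx$, averaged over $t$. Define
\[
(\delta,\delta')=\sum_{|\tau|\ \mathrm{even}}\frac{w(\tau)}{|\tau|}\,\E t^{|\tau|}\,M_\tau(\delta)M_\tau(\delta'),\qquad|\delta|^2=(\delta,\delta).
\]
If $\delta^t$ is the image of $\delta$ under $x\mapsto\sqrt{|t|}\,x$, then $|\delta|^2=\E\|\delta^t\|^2$.

The Poisson family in the trial function has law $e_\pi=\exp_*(c(\hat\pi-\emptyset))$, and
\[
G(\pi)=\ln2+\alpha\E\ln\cosh(\beta J)+S(e_\pi)+\alpha|\pi|^2 .
\]
Let $T\pi$ be the law of $[\bx]$ under $e_\pi$. This is the cavity map of ref.~\cite{mp}. Each derivative in a direction $\delta$ of mass zero multiplies $e_\pi$ by $c\hat\delta$. Since $e_\pi$ is the square of $e_\pi^{1/2}=\exp_*(\alpha(\hat\pi-\emptyset))$, equations (\ref{join}) and (\ref{pos}) give
\begin{align}
G'&=c\,(\pi-T\pi,\delta),\label{d1}\\
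G''&=c|\delta|^2-c^2\|\hat\delta*e_\pi^{1/2}\|^2\ \ge\ c|\delta|^2-c^2\|\hat\delta\|^2,\label{d2}\\
G''''&=-c^4\|\hat\delta*\hat\delta*e_\pi^{1/2}\|^2\ \le\ -\kappa\|\hat\delta*\hat\delta\|^2 .\label{d4}
\end{align}
The inequalities follow from Lemma \ref{contr}(i). For the second one, note that $e_\pi^{1/2}$ has an inverse of total variation at most $e^{2\alpha}$. The concavity of $S(e_\pi)$ shown in (\ref{d2}) is a diluted analogue of a result of H.-B.~Chen, V.~Issa and J.-C.~Mourrat$^{\cite{cim}}$ for Gaussian cavity fields.

We call $\pi$ {\em stationary} if $M_\tau(T\pi)=M_\tau(\pi)$ for all $\tau$. For strict $m$, a minimizer of $G(\cdot,m)$ is stationary, as one sees by taking $\delta=T\pi-\pi$ in (\ref{d1}). Inserting trivial levels preserves stationarity.

\begin{lemma}\label{growth}
Let $m$ be strict, let $\pi_1$ minimize $G(\cdot,m)$, and let $\pi_0$ be stationary. Then
\[
G(\pi_0)-G(\pi_1)\ge\kappa|\pi_0-\pi_1|^4 .
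\]
\end{lemma}
{\bf Proof}. Put $\delta=\pi_0-\pi_1$ and $F(s)=G(\pi_1+s\delta)$. Then $F'(0)=F'(1)=0$ and $F''(0)\ge0$. Since $\int_0^1F''=0$, (\ref{d2}) gives $|\delta|^2\le c\|\hat\delta\|^2$.

Regard a number $u\in(0,1)$ as a constant nested law. Computing $S(\hat\delta*\hat\delta*(u-\emptyset))$ in two ways with (\ref{pos}), we find
\[
\|\hat\delta\|^2=\langle\phi(\hat\delta*u),\phi(\hat\delta)\rangle-\langle\phi(\hat\delta*\hat\delta),\phi(u)\rangle .
\]
Let $\chi_t(z)=\sqrt r\,\theta_u(\mathrm{sgn}(t)\sqrt{|t|}\,z)$. By the Schwarz inequality, $\E t^n\le r^n$ and Lemma \ref{contr}(ii), the first scalar product is at most
\[
|\delta|\;\E\|\chi_t\delta^t\|\le|\delta|^2\sup_{|t|\le r}\eps(\chi_t).
\]
As $u\to1$ the image of $\chi_t$ shrinks to the point $\sqrt r$, uniformly in $t$. We fix $u$ so that the supremum is at most $1/(2c)$. Then $\|\hat\delta*\hat\delta\|\ge\kappa|\delta|^2$, and (\ref{d4}) gives $F''''\le-\kappa|\delta|^4$. Interpolating $F'$ at the nodes $0,0,1$ yields
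\[
F'(s)\ge F''(0)\,s(1-s)+\tfrac{\kappa}{6}|\delta|^4s^2(1-s).
\]
Integrate over $[0,1]$. $\Box$

\medskip
We shall also need one scalar overlap. Let $\zeta(z)=(1-z)/(1+z)$, acting on nested laws with the tilt by $\ln(1+X)$. For $|b|\le\sqrt r$, Lemma \ref{contr}(ii) applies to $z\mapsto\frac14(1-\sqrt r)\zeta(bz)$. Hence, for $\mu$ of mass zero,
\begin{equation}\label{zeta}
\sum_{|\tau|=n}w(\tau)\Big(\int M_\tau(\zeta(bx))\,d\mu(x)\Big)^2\le C^n\|\mu\|^2 .
\end{equation}
Let $Q$ be the law obtained by drawing $t$ and $x\sim\pi$, both counted in $\cF_0$, and tilting the chain by $\ln(1+tX)$. Put
\[
q_a(\pi)=\E_Q\big(\E_Q[\zeta(tX)\mid\cF_a]\big)^2,\qquad v_a=q_a-q_{a-1}\ge0 .
\]
Taking $n=2$, $\mu=(\pi-\pi')^t$ and $b=\mathrm{sgn}(t)\sqrt{|t|}$ in (\ref{zeta}), and averaging over $t$, we get
\begin{equation}\label{qdist}
\sum_{a=0}^K(m_{a+1}-m_a)\big(q_a(\pi)-q_a(\pi')\big)^2\lesssim|\pi-\pi'|^2 .
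\end{equation}

\section{Replica Symmetry Breaking and the Error of the Ultrametric RaMOSt}\label{rsb}

We first measure how much randomness a level $a\in\{1,\dots,K\}$ carries. Let $\phi_a$ and $S_a$ be $\phi$ and $S$ for the space $\cX_{K-a}$ and the parameters $m_{a+1},\dots,m_K$. Let $\tilde X_a$ be a second draw from $X_{a-1}$, and put
\[
\rho=\|\phi_a(\sqrt r X_a)-\phi_a(\sqrt r\tilde X_a)\|,\qquad\Delta_a=\E\rho^2 .
\]

\begin{lemma}\label{sum}
$\sum_{a=1}^K\Delta_a\le-2\ln(1-r)$.
\end{lemma}
{\bf Proof}. Let $k_a(x,y)=\langle\phi_a(\sqrt rx),\phi_a(\sqrt ry)\rangle$, which is $-\Phi(\ln(1-rXY))$ over the levels after $a$. By Jensen's inequality, $k_{a-1}(X_{a-1},X_{a-1})\le\E[k_a(X_a,\tilde X_a)\mid X_{a-1}]$. Therefore
\[
\Delta_a\le2\E k_a(X_a,X_a)-2\E k_{a-1}(X_{a-1},X_{a-1}).
\]
The sum telescopes, and $0\le k_a(x,x)\le-\ln(1-r)$. $\Box$

\medskip
Now split level $a$ into two levels with parameters $\mu\le\nu$ in $[m_{a-1},m_{a+1}]$. Let $\pi^\downarrow$ be the law in which $X_a$ is drawn at the first of them, the second being trivial. Let $\pi^\uparrow$ be the law in which the roles are exchanged. Put $D=\pi^\downarrow-\pi^\uparrow$, and let $H(p,\mu,\nu)$ be the trial function of
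\[
\pi_p=p\pi^\downarrow+(1-p)\pi^\uparrow .
\]
When $\mu=m_{a-1}$ and $\nu=m_{a+1}$, both new levels merge with their neighbours. Thus $H(p,m_{a-1},m_{a+1})$ is the trial function of a structure with $K-1$ levels, in which the parameter $m_a$ no longer appears.

If $m_a<m_{a+1}$, we define
\[
W_a=\lim_{\eta\downarrow0}\eta^{-1}\|\hat D*\hat D\|^2\ge0,
\]
where the norm is computed with $(\mu,\nu)=(m_a,m_a+\eta)$. The limit exists by (\ref{Kdef}) below. The next three propositions are proved in Appendices \ref{appA}, \ref{appB} and \ref{appC}.

\begin{proposition}\label{remove}
Let $m$ be strict and $\pi$ stationary. Put $h=m_{a+1}-m_{a-1}$ and $p=(m_{a+1}-m_a)/h$. Then
\begin{multline*}
H(p,m_{a-1},m_{a+1})-G(\pi,m)\le hp(1-p)(1-2p)\,\frac{\partial G}{\partial m_a}(\pi,m)\\
-\kappa hp^2(1-p)^2W_a+C\big(h^2\Delta_a^3+h^3\Delta_a^2\big).
\end{multline*}
\end{proposition}

\begin{proposition}\label{coer}
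There is a constant $\eps_0>0$ such that, whenever $m_a<m_{a+1}$ and $0<\eps\le\eps_0$,
\[
v_a^2\lesssim\eps\Delta_a^2+\eps^{-2}\sqrt{W_a}.
\]
\end{proposition}

\begin{proposition}\label{nors}
If $c\,\E t^2>1$, then $G_1<G_0$.
\end{proposition}

We can now state our main result.

\begin{theorem}\label{main}
Let $J$ be bounded and symmetric, and let $\alpha,\beta>0$. If $2\alpha\E\tanh^2(\beta J)>1$, there are $0<\kappa\le C<\infty$ such that
\[
\frac{\kappa}{K^4}\le G_K+\beta f\le\frac{C}{K^4}\qquad\text{for all }K\ge1 .
\]
Otherwise $G_K=-\beta f=\ln2+\alpha\E\ln\cosh(\beta J)$ for all $K$.
\end{theorem}
{\bf Proof}. The last statement is the known high temperature result$^{\cite{gt}}$. It also follows from Theorem \ref{mpf} and (\ref{d2}): since $\|\hat\delta\|^2\le\E t^2\,|\delta|^2$, the function $G$ is convex when $c\,\E t^2\le1$, and the law concentrated on $X=0$ is stationary.

\smallskip
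{\em Upper bound.} Let $(\pi,m)$ attain $G_K$. If $m$ is not strict, then $G_{K-1}=G_K$. Otherwise $\pi$ is stationary and $\partial G/\partial m_a=0$ for every $a$. By Lemma \ref{sum},
\[
\sum_{a=1}^K\big(m_{a+1}-m_{a-1}+\Delta_a\big)\le C,
\]
so some level has $h+\Delta_a\le C/K$. Proposition \ref{remove} at this level gives
\[
G_{K-1}-G_K\le CK^{-5}.
\]
Summing over the number of levels and using Theorem \ref{mpf}, we obtain $G_K+\beta f\le CK^{-4}$.

\smallskip
{\em Lower bound.} Let $\pi^L$ be a minimizer for the uniform parameters $m_a=a/L$, $1\le a<L$. We show that a fixed part of the growth of $q_a(\pi^L)$ takes place in steps of order $1/L$. A function with $K$ jumps cannot follow such growth closely.

First, the total growth is bounded below. By Theorem \ref{mpf} and continuity in $m$, we have $G(\pi^L)\to-\beta f$. By Proposition \ref{nors}, $-\beta f<G_0$. Replacing $X$ with $\E[X\mid\cF_0]$ gives a structure with no levels. The logarithms in the trial function are Lipschitz in each $X^i$, and a tilt involving $d$ sites has density at most $C^d$. Hence
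\[
G_0-G(\pi^L)\lesssim\E\big|X-\E[X\mid\cF_0]\big|\lesssim\Big(\sum_av_a\Big)^{1/2}.
\]
The last step holds because $\sum_av_a=\E_Q\Var_Q(\zeta(tX)\mid\cF_0)$, the density of $Q$ is bounded below, $|\zeta'|\ge1/2$ and $\E t^2>0$. So there is a constant $V>0$ with $\sum_av_a\ge V$ for all large $L$.

Next apply Proposition \ref{remove} to $\pi^L$, where $p=1/2$ and $h=2/L$. The left side is non-negative by minimality, and the first term on the right vanishes. Therefore
\[
W_a\lesssim\Delta_a^3/L+\Delta_a^2/L^2 .
\]
By Proposition \ref{coer} and Young's inequality, for every $\eps>0$ there is $\Lambda$, independent of $L$ and $a$, such that $v_a\le\eps\Delta_a+\Lambda/L$. Using Lemma \ref{sum}, fix $\eps$ so that $\eps\sum_a\Delta_a\le V/2$. Then the numbers $v_a'=\min(v_a,\Lambda/L)$ satisfy $\sum_av'_a\ge V/2$.

Now take any strict $m$ with $K$ rational entries, and let $\pi_0$ minimize $G(\cdot,m)$. Let $L$ be a large multiple of the denominators. After inserting trivial levels, $\pi_0$ is stationary for the uniform parameters. The indices $0,\dots,L-1$ fall into $K+1$ intervals $I$ on which $q_a(\pi_0)$ is constant. Let $y_I$ be the increase over $I$ of $q'_a=\sum_{b\le a}v'_b$. For large $L$,
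\[
\sum_Iy_I\ge V/2-K\Lambda/L\ge V/4 .
\]
Since $|q_a(\pi^L)-q_b(\pi^L)|\ge|q'_a-q'_b|$, the variance of $q(\pi^L)$ over $I$ is at least that of $q'$. At one end of $I$, the sequence $q'$ is at distance at least $y_I/2$ from its mean. It stays at distance at least $y_I/4$ for at least $y_IL/(4\Lambda)$ indices. Hence
\[
\frac1L\sum_{a=0}^{L-1}\big(q_a(\pi^L)-q_a(\pi_0)\big)^2\ge\sum_I\frac{y_I^3}{64\Lambda}\ge\frac{(V/4)^3}{64\Lambda(K+1)^2}.
\]
By (\ref{qdist}), $|\pi_0-\pi^L|^2\ge\kappa K^{-2}$. Lemma \ref{growth} now gives
\[
G(\pi_0,m)+\beta f\ge G(\pi_0)-G(\pi^L)\ge\kappa K^{-4}.
\]
The constant does not depend on $m$, and strict rational $m$ are dense. $\Box$

\medskip
The optimal trial multi-overlaps converge as well. Let $\pi_K$ and $\pi_{K'}$ be optimal with $K\le K'$ levels. Merge redundant levels, and write both on the union of their parameters. Both are stationary there, and both are within $CK^{-4}$ of the minimum. Lemma \ref{growth} then gives $|\pi_K-\pi_{K'}|\le C/K$.

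\section{Conclusions}

To reach precision $\eps$ in the spin glass phase of the Viana-Bray model, a number of ultrametric levels of order $\eps^{-1/4}$ is both necessary and sufficient. In particular no finite breaking of replica symmetry is exact there, whatever the cavity fields. This applies to the trial functions of ref.~\cite{ds2} even without an external field. Dilution brings in all the multi-overlaps, but it leaves unchanged the exponent predicted for the SK model.

We have not shown that $K^4(G_K+\beta f)$ converges. Our constants are not uniform as $\beta\to\infty$, and the proof uses both the boundedness of $J$ and the absence of an external field.

\appendix

\section{The Cavity Energy at One Level}\label{appA}

Fix the level $a$, and write $\Delta=\Delta_a$, $W=W_a$. Let $\omega_i=(t_i,X^i_0,\dots,X^i_a)$, $i\le d$, be independent sites. For a bounded $Y(\omega)$ and $B\subset\{1,\dots,d\}$, define $\cS_{B,\mu,\nu}(Y)$ as follows. Apply $\Phi_\nu$ to the variables $X_a^i$ with $i\notin B$, then $\Phi_\mu$ to those with $i\in B$. Then apply $\Phi_{m_{a-1}},\dots,\Phi_{m_1}$ to the earlier levels, and take the expectation. This is smooth in $(\mu,\nu)\in[0,1]^2$. Up to an additive constant,
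\begin{equation}\label{Hrep}
H(p,\mu,\nu)=\E\,\cS_{B,\mu,\nu}(Y^{\rm cav})-\alpha\,\E\,\cS_{B,\mu,\nu}(Y^{\rm int}),
\end{equation}
where each site belongs to $B$ independently with probability $p$. In the first term $d=P_c$ and $Y^{\rm cav}=S_a(t_1X_a^1,\dots,t_dX_a^d)$. In the second $d=2$, and $Y^{\rm int}$ is $\Phi(\ln(1+t_1X^1X^2))$ over the levels after $a$.

The derivative $(\partial_\mu+\partial_\nu)\cS_{B,\mu,\nu}$ at $\mu=\nu$ does not depend on $B$. Therefore
\begin{equation}\label{Kdef}
\sum_B(-1)^{d-|B|}\cS_{B,m_a,m_a+\eta}(Y)=-\eta\,\cK(Y)+O(\eta^2),
\end{equation}
where $\cK=\sum_B(-1)^{d-|B|}\cK_B$ and $\cK_B=\partial_\mu\cS_{B,\mu,m_a}|_{\mu=m_a}$. For $d=4$ and $Y=Y^{\rm cav}$, the left side is $S(\hat D^{*4})=-\|\hat D*\hat D\|^2$. So in that case $\cK(Y^{\rm cav})=W$.

\begin{lemma}\label{dom}
Let $\partial$ be a derivative in $(\mu,\nu)$ of order $j\ge0$, with $1\le j+k\le12$. The $k$-th differential in $Y$ satisfies
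\[
\big|\partial\,\cS^{(k)}_{B,\mu,\nu}(Y)[f_1,\dots,f_k]\big|\le Ce^{C\|Y\|_\infty}\sup\E\prod_{l\le k}|f_l(\omega^l)| .
\]
The supremum is over laws under which the rows $(\omega_i^1,\dots,\omega_i^k)$ are independent for different $i$, and each $\omega_i^l$ is distributed as $\omega_i$.
\end{lemma}
{\bf Proof}. The functional is a composition of three maps: $\Phi_\nu$, $\Phi_\mu$, and $\E\ln\sum_\gamma\xi_\gamma e^{(\cdot)_\gamma}$ for the cascade of depth $a-1$. The $k$-th differential of $\Phi_\mu$ is $\mu^{k-1}$ times a joint cumulant under the weight $e^{\mu Y}$. The differentials of the last map are cumulants too. Derivatives in $\mu$ add factors bounded by powers of $\|Y\|_\infty$. For $k=0$ this follows by writing $\Phi_\mu(Y)$ as the average, over $u\in[0,1]$, of the mean of $Y$ under the weight $e^{u\mu Y}$.

Apply the chain rule, expand the cumulants into moments of replicas, and bound every normalized weight by $e^{2\|Y\|_\infty}$. A bounded number of untilted expectations remain. In each of them the replicas sit at leaves sampled from $\xi$, and they share or redraw the $X_a^i$ in a fixed pattern. Given the leaves, the rows are independent and have the stated marginals. $\Box$

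\medskip
We use a form of the Hoeffding decomposition. Let $\E_i$ average over $X^i_a$ given $X^i_{a-1}$, and put
\[
Y^s=\prod_{i\le d}\big(s_i+(1-s_i)\E_i\big)Y,\qquad f_I=\Big(\prod_{i\in I}\partial_{s_i}\Big)Y^s,\qquad s\in[0,1]^d .
\]
At $s_i=0$ no tilt depends on $X_a^i$. So at that point $\cS_{B,\mu,\nu}(Y^s)$ does not depend on whether $i\in B$, and its derivative in $s_i$ vanishes. If $\nabla_i$ is the difference between the values at $s_i=1$ and $s_i=0$, it follows that
\begin{equation}\label{twice}
\Big(\prod_{i\in A}\nabla_i\Big)\cS_{B,\mu,\nu}(Y^s)=\int_{[0,1]^A}\Big(\prod_{i\in A}(1-s_i)\,\partial^2_{s_i}\Big)\cS_{B,\mu,\nu}(Y^s)\,ds .
\end{equation}
The derivative on the right is a sum of terms $\cS^{(k)}[f_{I_1},\dots,f_{I_k}]$, in which the non-empty sets $I_l\subset A$ cover each element of $A$ twice.

Let $\rho_i=\E[\rho\mid\omega_i]$ for site $i$, so that $\E\rho_i^2\le\Delta$. For $d=4$ and $Y=Y^{\rm cav}$, put $U=16\,\E f_{1234}^2$.

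\begin{lemma}\label{diff}
Let $Y$ be $Y^{\rm cav}$ or $Y^{\rm int}$. For distinct $i,j,k\in I$,
\[
|f_I|\le C^d\rho_i,\qquad|f_I|\le C^d\rho_i\rho_j,\qquad
\E\big[f_I^2\mid\omega_l,\ l\ne i,j,k\big]\le C^d\Delta\sqrt U .
\]
\end{lemma}
{\bf Proof}. We have $Y^{\rm int}=-\langle\phi_a(\sqrt{|t_1|}X_a^1),\phi_a(\mp\sqrt{|t_1|}X_a^2)\rangle$, so for this function the claim is the Schwarz inequality.

For $Y^{\rm cav}$, let $\epsilon_i$ be the difference of the Dirac masses at $t_iX^i_a$ and $t_i\tilde X^i_a$. Its norm is at most the value of $\rho$ at site $i$. For the three claims we write $f_I$ as a mixture, of total weight at most $2^d$, of the quantities
\[
S_a(\epsilon_i*\by),\qquad S_a(\epsilon_i*\epsilon_j*\by),\qquad S_a(\epsilon_i*\epsilon_j*\epsilon_k*\by)
\]
respectively, where $\by$ comes from the other sites. By (\ref{join}), (\ref{pos}) and Lemma \ref{contr}(i), the first two are bounded by $C\sqrt d\,\|\epsilon_i\|$ and $\|\epsilon_i\|\|\epsilon_j\|$.

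Let $\mathsf C$ be the covariance operator of $\phi_a(\epsilon_1*\epsilon_2)$. By (\ref{pos}) and the symmetry of the $t_i$,
\[
U=\E\,S_a(\epsilon_1*\epsilon_2*\epsilon_3*\epsilon_4)^2=\tr\mathsf C^2 .
\]
So for fixed $\by$ the third quantity has mean square at most $\|\mathsf C\|_{\rm op}\,\E\|\epsilon_k*\by\|^2\le\sqrt U\,\Delta$. $\Box$

\begin{lemma}\label{UW}
$U\lesssim W+\Delta^4$.
\end{lemma}
{\bf Proof}. Take $d=4$ and $Y=Y^{\rm cav}$. Since $\cK(Y^s)=0$ when some $s_i=0$, $W$ is given by (\ref{twice}) with $\cK$ in place of $\cS$ and $A=\{1,2,3,4\}$. Put $f=f_{1234}$ and $\Theta^2=\Delta^4+\Delta^2\sqrt U$.

Call {\em small} a product of the form $\rho_1\rho_2\rho_3\rho_4$, or of the form $|f_I|\rho_i$ with $I\supset A\setminus\{i\}$, the factors being evaluated at arbitrary replicas. By Lemma \ref{diff} and the independence of the rows, a small product has $L^2$ norm at most $C\Theta$.

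Consider $k\ge3$ sets covering each index at least twice. If one of them is $A$, the product of the other $|f_{I_l}|$ is bounded by a constant times a small product. If none is $A$, the whole product is bounded by a constant times two small products. Indeed, keep the factors of two triples, or of all the triples if there are fewer than two, and apply the first two bounds of Lemma \ref{diff} to the remaining factors. By Lemma \ref{dom}, every term with $k\ge3$ is thus $O(\sqrt U\Theta+\Theta^2)$.

The terms with $k=2$ add up to $8\,\cK^{(2)}(Y^s)[f,f]$. The derivatives of this expression in $s$ are again terms with $k=3$. Hence
\[
W=\tfrac12\cK^{(2)}(Y^0)[f,f]+O(\sqrt U\Theta+\Theta^2).
\]
The function $Y^0$ is $\cF_{a-1}$-measurable. Expanding $\Phi_\mu$ to second order gives
\[
\cK_B^{(2)}(Y^0)[f,f]=\E'\Var\big(\E[f\mid\cF_{a-1},(X_a^i)_{i\in B}]\ \big|\ \cF_{a-1}\big),
\]
where $\E'$ is tilted by $Y^0$. This is zero unless $B=A$, and then it equals $\E'f^2\ge\kappa U$. We obtain
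\[
U\lesssim W+U^{3/4}\Delta+U^{1/2}\Delta^2+\Delta^4,
\]
and Young's inequality finishes the proof. $\Box$

\medskip
Put $g(p)=\partial_\mu H(p,m_a,m_a)$. By (\ref{Hrep}),
\[
g(0)=0,\qquad g(1)=\partial G/\partial m_a,\qquad\partial_\nu H(p,m_a,m_a)=g(1)-g(p).
\]
The $d$-th term of (\ref{Hrep}) is a polynomial of degree $d$ in $p$, and Lemma \ref{dom} bounds its derivatives by $C^d$. So the expansion
\begin{equation}\label{first}
H(p,m_a,m_a+\eta)=G+\eta\big(g(1)-g(p)\big)+O(\eta^2)
\end{equation}
can be differentiated in $p$. If $m_a<m_{a+1}$, comparing it with (\ref{d4}) for $\delta=D$ gives
\begin{equation}\label{g4}
g''''(p)\ge\kappa W,\qquad0\le p\le1 .
\end{equation}

\noindent{\bf Proof of Proposition \ref{remove}}. Write $\bar p=1-p$ and $\Gamma=\Delta^3+\Delta\sqrt U$. Decompose $\cS_{B,\mu,\nu}(Y)=\sum_A\cS^A$, where $\cS^A$ is (\ref{twice}) with $s_i=0$ outside $A$. The term $\cS^A$ depends on $B$ only through $B\cap A$. Collecting the terms of (\ref{Hrep}) with $|A|=0,1,2$ and $|A|\ge3$, we get for all $p$
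\begin{multline*}
H(p,\mu,\nu)=H_0+pH_1(\mu)+\bar pH_1(\nu)\\
+p^2H_2(\mu,\mu)+2p\bar pH_2(\mu,\nu)+\bar p^2H_2(\nu,\nu)+R(p,\mu,\nu),
\end{multline*}
with smooth $H_1$ and $H_2$.

By Lemmas \ref{dom} and \ref{diff}, the derivatives of $H_2$ up to order three are $O(\Delta^2)$. If $|A|\ge3$, apply (\ref{twice}) to three indices of $A$. A term in which zero, one or two of the sets $I_l$ are triples is bounded by $C^d$ times $\Delta^3$, $(\Delta^3\cdot\Delta\sqrt U)^{1/2}$ or $\Delta\sqrt U$ respectively. So the second derivatives of $\cS^A$ in $(\mu,\nu)$ are $O(C^d\Gamma)$, and those of $R$ and $\partial_pR$ are $O(\Gamma)$.

We now use stationarity. The law $\pi^\uparrow$ with $\nu=m_a$, and the law $\pi^\downarrow$ with $\mu=m_a$, are both $\pi$ with a trivial level inserted. By (\ref{d1}),
\begin{equation}\label{stat}
\partial_pH(0,\mu,m_a)=0,\qquad\partial_pH(1,m_a,\nu)=0
\end{equation}
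for $m_{a-1}\le\mu\le m_a\le\nu\le m_{a+1}$. Differentiating (\ref{stat}) once gives $g'(0)=g'(1)=0$. Differentiating it twice gives
\[
H_1''(\mu)+2\partial_\mu^2H_2(\mu,m_a)=O(\Gamma),\qquad H_1''(\nu)+2\partial_\nu^2H_2(m_a,\nu)=O(\Gamma).
\]
Put $b=-H_1''(m_a)/2$ and $b'=\partial_\mu\partial_\nu H_2(m_a,m_a)$. For arguments in $[m_{a-1},m_{a+1}]$ we then have, up to errors $O(\Gamma+h\Delta^2)$,
\[
H_1''=-2b,\qquad\partial_\mu^2H_2=\partial_\nu^2H_2=b,\qquad\partial_\mu\partial_\nu H_2=b' .
\]

Take $p$ as in the statement. The displacements $x=m_{a-1}-m_a=-\bar ph$ and $y=m_{a+1}-m_a=ph$ satisfy
\[
px+\bar py=0,\qquad px^2+\bar py^2=p\bar ph^2 .
\]
Expand $H$ around $(\mu,\nu)=(m_a,m_a)$. The linear term is $h(pg(1)-g(p))$. Up to $O(p\bar ph^2(\Gamma+h\Delta^2))$, the quadratic remainder coming from $H_1$ and $H_2$ is
\[
-b(px^2+\bar py^2)+b(px^2+\bar py^2)+b'(px+\bar py)^2=0 .
\]
For a given $B$, the quadratic remainder of the terms in $R$ is at most
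\[
C^d\Gamma\big(x^2\mathbf 1_{B\ne\emptyset}+y^2\mathbf 1_{B^c\ne\emptyset}\big),
\]
and the two events have probabilities at most $dp$ and $d\bar p$. Altogether,
\begin{equation}\label{taylor}
H(p,m_{a-1},m_{a+1})-G=h\big(pg(1)-g(p)\big)+O\big(p\bar ph^2(\Gamma+h\Delta^2)\big).
\end{equation}
Since $g(0)=g'(0)=g'(1)=0$, Hermite interpolation and (\ref{g4}) give
\[
g(p)\ge(3p^2-2p^3)g(1)+\kappa p^2\bar p^2W .
\]
Note that $p-3p^2+2p^3=p\bar p(1-2p)$. Finally, $\Gamma\lesssim\Delta^3+\Delta\sqrt W$ by Lemma \ref{UW}, and
\[
Cp\bar ph^2\Delta\sqrt W\le\tfrac\kappa2hp^2\bar p^2W+\tfrac{C^2}{2\kappa}h^3\Delta^2 .
\]
Inserting these bounds in (\ref{taylor}) proves the proposition. $\Box$

\section{The Increment of the Overlap}\label{appB}

{\bf Proof of Proposition \ref{coer}}. Take two sites as in Appendix \ref{appA}. Add a third site with $t_3=1$, whose value $X^3=\pm1/2$ is decided by a fair coin at level $a$. Let $u=(1-\eps)/(1+\eps)$ and
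\[
Y_\eps=S_a(t_1X_a^1,t_2X_a^2,X_a^3,u)-\ln\tfrac{1+u}2 .
\]
We estimate $\cK(Y_\eps)$, with $d=3$, in two ways.

Let $D_3$ be the measure $D$ for the third site. With $(\mu,\nu)=(m_a,m_a+\eta)$, we have $M_\tau(D_3)=0$ unless two leaves of $\tau$ meet between the two new levels. Among the shapes with $n$ leaves, these have total weight at most $n^2\eta$. Hence $\|D_3\|^2\lesssim\eta$. By (\ref{pos}) and Lemma \ref{contr}(i),
\[
|S(\hat D*\hat D*D_3*u)|\le\|\hat D*\hat D\|\,\|D_3\| .
\]
Dividing by $\eta$ and using (\ref{Kdef}), we get
\begin{equation}\label{up}
|\cK(Y_\eps)|\lesssim\sqrt W .
\end{equation}

For the second estimate, let $\ell_i$ be $\Phi(\ln(1+t_iX^i))$ over the levels after $a$, and let $w_a$ be the weights of shapes for those levels. Since
\[
(1+u)A_++(1-u)A_-=(1+u)A_+\Big(1+\eps\prod_{i\le3}\zeta(t_iX^i)\Big),
\]
equation (\ref{chain}) gives, for small $\eps$,
\[
Y_\eps=\sum_{i\le3}\ell_i-\sum_\tau\frac{w_a(\tau)}{|\tau|}(-\eps)^{|\tau|}\prod_{i\le3}M_\tau\big(\zeta(t_iX_a^i)\big).
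\]
Each moment is bounded by $C^{|\tau|}$. When $X_a^i$ is redrawn, for $i=1$ or $2$, (\ref{zeta}) bounds the change in the moments of order $n$ by $C^n\rho$ in $L^2(w_a)$. The change in $\ell_i$ is at most $C\rho$, by the Schwarz inequality. So, for $0\le\eps\le\eps_0$, the functions $f_1,f_2,f_{12}$ built from $Y_\eps$ are bounded by $C\rho_1$, $C\rho_2$, $C\rho_1\rho_2$, and so are their first three derivatives in $\eps$. From (\ref{twice}) with $A=\{1,2\}$ and Lemma \ref{dom} we conclude
\begin{equation}\label{third}
|\partial_\eps^3\cK(Y_\eps)|\lesssim\Delta^2 .
\end{equation}

It remains to find the Taylor polynomial at $\eps=0$. We may assume $m_a>0$, since the result is continuous in $m_a$. Let $Q^\eps$ be the tilt by $Y_\eps$ and $P$ the untilted law. Let a subscript $B$ denote the conditional law of $(X_a^i)_{i\in B}$ given $\cF_{a-1}$. The derivative of $\Phi_\mu$ in $\mu$ is a relative entropy divided by $\mu^2$, so
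\[
m_a^2\,\cK_B(Y_\eps)=\E_{Q^\eps}\ln\frac{dQ_B^\eps}{dQ_B^0}+\E_{Q^\eps}\ln\frac{dQ_B^0}{dP_B}.
\]
The sites are independent under $Q^0$. The last term is therefore additive in $B$, and drops out of $\cK$. The coefficient of $\eps$ in $Y_\eps$ is $z_1z_2z_3$, where $z_i=\E_Q[\zeta(t_iX^i)\mid\cF_a]$. So the first term is
\[
\tfrac12m_a^2\eps^2\,\E_{Q^0}\Var_{Q^0}\big(\E_{Q^0}[z_1z_2z_3\mid\cF_{a-1},(X_a^i)_{i\in B}]\ \big|\ \cF_{a-1}\big)+O(\eps^3).
\]
The alternating sum over $B$ of these variances is $\prod_i\Var_{Q^0}(z_i\mid\cF_{a-1})$. Its mean is $v_a^2v^*$, where the variance $v^*$ of the third site is bounded below by an absolute constant. With (\ref{third}) this gives
\[
\cK(Y_\eps)=\tfrac12\eps^2v_a^2v^*+O(\eps^3\Delta^2).
\]
Comparison with (\ref{up}) proves the proposition. $\Box$

\section{The Replica Symmetric RaMOSt}\label{appC}

The failure of replica symmetry has long been predicted for this model; see ref.~\cite{mp} and the references there. We prove it using the one-step solution with $m_1=0$, an object familiar from the cavity method.

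\medskip
\noindent{\bf Proof of Proposition \ref{nors}}. Let $\pi_*$ attain $G_0$. It is stationary, and a law on $[-1,1]$ is determined by its moments, so $T\pi_*=\pi_*$. Moreover $\pi_*$ is not concentrated at $0$. Indeed, move from that law towards the uniform law on $\{\pm z\}$. The first derivative vanishes, and the second is
\[
c\sum_{n\ \mathrm{even}}\frac{z^{2n}}{n}\,\E t^n\,(1-c\,\E t^n),
\]
which is negative for small $z$.

Take $K=1$ and $m_1=0$, so that there is no tilt. Consider a Galton-Watson tree with offspring $P_c$ and independent copies of $t$ on its edges. Put independent values of law $\pi_*$ at depth $n$, and propagate them to the root by the rule $[t_1x_1,\dots,t_dx_d]$. Let $x^{(n)}\in\cX_1$ be the law of the value at the root, given the tree and its couplings.

Since $T\pi_*=\pi_*$, the sequence $x^{(n)}$ is a measure-valued martingale, and it converges weakly almost surely. The law of $x^{(n+1)}$ is the image under $T$ of the law of $x^{(n)}$. By continuity, the law $\pi$ of the limit satisfies $T\pi=\pi$. The limit is almost surely a symmetric measure, and its mean is $\pi_*$. Hence $G(\pi,0)=G_0$ and $v_1>0$. Letting $\eps\to0$ in Proposition \ref{coer} shows that $W_1>0$. So $g''''>0$ by (\ref{g4}).

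At $m_1=0$ we have
\[
\cK_B(Y)=\tfrac12\E\Var\big(\E[Y\mid\cF_0,(X^i)_{i\in B}]\mid\cF_0\big)=\tfrac12\sum_{\emptyset\ne A\subset B}\E Y_A^2,
\]
where the $Y_A$ are the Hoeffding components of $Y$ given $\cF_0$. The term $Y^{\rm int}$ involves only two sites. So the coefficient of $p^j$ in $g(p)$ is non-negative for every $j\ge3$, and therefore $g'''>0$ on $(0,1]$.

Finally we check that $g'(0)=g'(1)=0$. By (\ref{d1}) and (\ref{first}), with $(\mu,\nu)=(0,\eta)$,
\[
-\eta g'(p)+O(\eta^2)=c\,(\pi_p-T\pi_p,D).
\]
For $p\in\{0,1\}$, each $M_\tau(\pi_p-T\pi_p)$ tends to zero with $\eta$, because $T\pi=\pi$ at $\eta=0$. The shapes with $n$ leaves and $M_\tau(D)\ne0$ have total weight at most $n^2\eta$, and $\E t^n\le r^n$. By dominated convergence the right side is $o(\eta)$, as required. It follows that
\[
\frac{\partial G}{\partial m_1}(\pi,0)=g(1)=-\frac12\int_0^1p(1-p)\,g'''(p)\,dp<0 .
\]
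Thus $G(\pi,m_1)<G_0$ for small $m_1>0$. $\Box$

\end{document}
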